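\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts,parskip,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\vol}{\operatorname{vol}}

\title{Breaking the Behrend barrier for the generalized\\ Ramsey number $f(n,5,9)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The generalized Ramsey number $f(n,5,9)$ is the least number of colors in an edge-coloring of $K_n$ in which any five vertices span at least nine colors. Erd\H{o}s and Gy\'arf\'as asked whether it is linear in $n$. Since 2000, the best upper bound has been $n\exp(O(\sqrt{\log n}))$, which comes from Behrend's progression-free sets. We prove that $f(n,5,9)\le n(\log n)^{O(\log\log\log n)}$. The same construction shows that graphs of maximum degree $\Delta$ have star chromatic index at most $\Delta(\log\Delta)^{O(\log\log\log\Delta)}$, and it gives the lower bound $n^2/(\log n)^{O(\log\log\log n)}$ in the Brown--Erd\H{o}s--S\'os $(7,4)$-problem.
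\end{abstract}

\section{Introduction}

A \emph{$(p,q)$-coloring} of $K_n$ is an edge-coloring in which any $p$ vertices span at least $q$ colors, and $f(n,p,q)$ is the least number of colors in such a coloring. This function goes back to Erd\H{o}s and Shelah~\cite{erdos}. Erd\H{o}s and Gy\'arf\'as~\cite{EG} proved that it first becomes linear in $n$ at $q=\binom p2-p+3$. For $p=5$ this case is now understood: Gomez-Leos, Heath, Parker, Schwieder, and Zerbib~\cite{GHPSZ} showed that $\frac67(n-1)\le f(n,5,8)\le n+o(n)$, and Bennett, Cushman, and Dudek~\cite{BCD} matched the lower bound asymptotically.

Since $f(n,5,10)=\binom n2$, the only nontrivial case above this threshold is $f(n,5,9)$, and here the order of growth is unknown. The probabilistic bound of Erd\H{o}s and Gy\'arf\'as is only $O(n^{3/2})$, and they asked whether the truth is linear. All known lower bounds are linear~\cite{axenovich,KK}. In the other direction, Axenovich~\cite{axenovich} used Behrend's sets without three-term progressions~\cite{behrend} to prove
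\[f(n,5,9)\le n\exp\bigl(O(\sqrt{\log n})\bigr).\]
By the theorem of Kelley and Meka~\cite{KM}, a progression-free set of $n$ integers needs an interval of length at least $n\exp((\log n)^{c})$ for some $c>0$, so denser progression-free sets could not change the shape of this bound. We replace Behrend's factor by one which is nearly polylogarithmic.

\begin{theorem}\label{thm:main}
We have $f(n,5,9)\le n(\log n)^{O(\log\log\log n)}$.
\end{theorem}

Our colorings are \emph{star edge-colorings}, that is, proper edge-colorings with no 2-colored path or cycle on four edges. Let $\chi'_s(G)$ be the least number of colors in a star edge-coloring of $G$. Dvo\v{r}\'ak, Mohar, and \v{S}\'amal~\cite{DMS}, again using progression-free sets, proved that $\chi'_s(G)\le \Delta\exp(O(\sqrt{\log\Delta}))$ when $G$ has maximum degree $\Delta$. We improve this as well.

\begin{theorem}\label{thm:star}
Every graph $G$ of sufficiently large maximum degree $\Delta$ has $\chi'_s(G)\le \Delta(\log \Delta)^{O(\log\log\log \Delta)}$.
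\end{theorem}

Let $f_3(n,7,4)$ be the largest number of edges in a 3-uniform hypergraph on $n$ vertices in which no seven vertices span four edges. The first open case of the conjecture of Brown, Erd\H{o}s, and S\'os~\cite{BES} says that $f_3(n,7,4)=o(n^2)$; see~\cite{GS} for its connection with edge-colorings and~\cite{KSW} for recent work. The construction of Ruzsa and Szemer\'edi~\cite{RS} gives the lower bound $n^2\exp(-O(\sqrt{\log n}))$.

\begin{theorem}\label{thm:bes}
We have $f_3(n,7,4)\ge n^2/(\log n)^{O(\log\log\log n)}$.
\end{theorem}

Behrend's argument works with the solutions of $a_1+a_2+a_3=0$ in a box in $\Z^d$, and it loses a factor exponential in $d$ because the sumset of a box is $2^d$ times larger than the box. We build a substitute for the box, called a frame, which is locally a copy of $\Z^d$ but does not suffer this loss. The construction has three stages. First, we use random rotations which move every vector through almost a right angle to obtain a frame of dimension $r$ at a cost polynomial in $r$. This leaves an unstructured label of $O(r\log r)$ bits on each vertex. Next, we show that the dimension of a frame can be doubled at polynomial cost without enlarging the labels. After $O(\log\log r)$ doublings, there are enough coordinates to encode the labels, and a final application of Behrend's argument finishes the proof. The doubling step is the main new ingredient. It is possible because the group $SO(m)$ has dimension about $m^2/2$, while its elements can be read one column at a time using only $O(m)$ lattice coordinates.

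Our use of inner products descends from Behrend~\cite{behrend}. Geometric constructions for the Ruzsa--Szemer\'edi problem were given by Gowers and Janzer~\cite{GJ}, finite approximations of a rotation group were studied by Gowers and Long~\cite{GL}, and Kong, Shangguan, and Wang~\cite{KSW} used a different nonlinear perturbation of addition for the $(9,6)$-problem. Our construction does not rely on their results. We do not determine whether $f(n,5,9)$ is linear.

Section~\ref{sec:tables} reduces all three theorems to a single statement, Theorem~\ref{thm:table}. Section~\ref{sec:tools} collects our tools, and Section~\ref{sec:UB} contains the construction.

\section{Reduction to tables}\label{sec:tables}

A \emph{system} consists of a finite set $T$ of \emph{states}, maps $v_i:T\to V_i$ to finite sets of \emph{vertices} for $i=1,2,3$, and a coloring $\chi:T\to[R]$. For $\{i,j,k\}=\{1,2,3\}$, a \emph{square of type $i$} is a quadruple $(s,s',t,t')$ of states, not necessarily distinct, with
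\[v_i(s)=v_i(s'),\qquad v_j(t)=v_j(s),\quad v_k(t)=v_k(s'),\qquad v_j(t')=v_j(s'),\quad v_k(t')=v_k(s).\]
Exchanging $j$ and $k$ only exchanges $t$ and $t'$. The square is \emph{balanced} if $\{\chi(s),\chi(s')\}=\{\chi(t),\chi(t')\}$ as multisets. A \emph{table} is a system in which $T=V_1\times V_2$ and $v_1,v_2$ are the projections.

\begin{theorem}\label{thm:table}
There is a constant $C$ such that the following holds with $F(n)=(\log n)^{C\log\log\log n}$. For all sufficiently large $n$, there is a table with $|V_1|=|V_2|=n$ and $R|V_3|\le nF(n)$ in which every balanced square has $s=s'$.
\end{theorem}

In such a table, distinct states share at most one vertex. Indeed, if $s$ and $s'$ have the same $v_i$ and the same $v_j$, then $(s,s',s',s)$ is a balanced square. In particular, $|V_3|\ge n$ and $R\le F(n)$.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:star}]
View the states as the edges of $K_{n,n}$, and give the edge $s$ the color $(v_3(s),\chi(s))$. This coloring is proper. If $t,s,s',t'$ were the consecutive edges of a 2-colored path or cycle, then $(s,s',t,t')$ would be a balanced square of type 1 or 2 with $s\ne s'$. Hence $\chi'_s(K_{n,n})\le nF(n)$. By~\cite[Section 3]{DMS}, we have
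\[\chi'_s(K_n)\le\sum_{i=1}^{\lceil\log_2n\rceil}2^{i-1}\chi'_s\bigl(K_{\lceil n/2^i\rceil,\lceil n/2^i\rceil}\bigr)
\qquad\text{and}\qquad
\chi'_s(G)\le\chi'_s(K_{\Delta+1})\cdot O(\log^2\Delta)\]
for every graph $G$ of maximum degree $\Delta$. Thus $\chi'_s(K_n)=O(nF(n)\log n)$, and Theorem~\ref{thm:star} follows.

In a proper edge-coloring, each color appears at most twice on five given vertices. If two colors appear twice, then these four edges form a bipartite graph of maximum degree two on at most five vertices, which must be a path or a 4-cycle. So every star edge-coloring of $K_n$ is a $(5,9)$-coloring, and Theorem~\ref{thm:main} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bes}]
Apply Theorem~\ref{thm:table} with $n'=\lfloor n/(3F(n))\rfloor$ in place of $n$. The triples $(v_1(s),v_2(s),v_3(s))$ in a largest color class form a linear 3-partite hypergraph with at most $n$ vertices and at least $(n')^2/F(n)$ edges. Suppose that four edges span at most seven vertices. If they used only one vertex of some part, then by linearity they would span nine vertices. Hence they use exactly two vertices of each of two parts $V_j,V_k$, and they cover all four pairs between these vertices. Two of the edges share a vertex of $V_i$, and these two are disjoint elsewhere. This gives a balanced square with $s\neq s'$, a contradiction.
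\end{proof}

\section{Inner products and rotations}\label{sec:tools}

From now on, $r$ is a sufficiently large even integer, and all implied constants are absolute. We write $|\cdot|$ for the Euclidean norm and $B_d(x)=\{a\in\Z^d:|a|\le x\}$. For matrices, $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ are the Frobenius inner product and norm. Floors of vectors and the product $\circ$ are taken coordinatewise. When a square $(s,s',t,t')$ is fixed and $p$ is a function of the state, we write $\Delta p=p(s)-p(s')$.

To \emph{record} a real function $p$ of the state \emph{to precision $\eta$} means to append $\lfloor p/\eta\rfloor$ to the color. The precision is 1 unless stated otherwise. A square which is balanced afterwards was also balanced before.

\begin{lemma}\label{lem:test}
Suppose that $\ip pq$ is recorded to precision $\eta$, and that a balanced square satisfies $p(t)=p(s)$, $p(t')=p(s')$, $q(t)=q(s')$, and $q(t')=q(s)$. Then $|\ip{\Delta p}{\Delta q}|<2\eta$. If $p$ and $q$ are integer vectors and $\eta=1$, then $\ip{\Delta p}{\Delta q}=0$.
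\end{lemma}

\begin{proof}
With $\psi=\ip pq$, we have $\ip{\Delta p}{\Delta q}=\psi(s)+\psi(s')-\psi(t)-\psi(t')$. The corresponding expression for $\lfloor\psi/\eta\rfloor$ vanishes because the square is balanced.
\end{proof}

The hypothesis holds whenever, among the four states, $p$ is determined by $v_j$ and $q$ is determined by $v_k$. Next, we need a standard way to round an orthogonal map.

\begin{lemma}\label{lem:round}
For each orthogonal $D\times D$ matrix $g$, there is a bijection $S_g:\Z^D\to\Z^D$ with $|S_g(a)-ga|\le\sqrt D$ for all $a$.
\end{lemma}

\begin{proof}
Consider the tiling of $\R^D$ by unit cubes centered at the points of $\Z^D$, and its image under $g$. By volume, any $k$ cubes of either tiling meet at least $k$ cubes of the other. Hall's theorem for locally finite graphs gives a perfect matching in which matched cubes intersect, and the centers of such cubes are at distance at most $\sqrt D$.
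\end{proof}

We fix one such map $S_g$ for each $g$. The next lemma, which uses a random intersecting code, lets us compare arbitrary labels using lattice coordinates.

\begin{lemma}\label{lem:label}
Let $K\ge2$ and $E\ge14\ln K$. There is a map $\varphi:[K]\to\{0,1\}^E$ with the following property. Suppose that $\lambda,\mu\in[K]$ and $a,b\in\Z^E$ are functions of the state with
\[\Delta\bigl(a+b+\varphi(\lambda)\circ\varphi(\mu)\bigr)=0\qquad\text{and}\qquad\ip{\Delta(2a+\varphi(\lambda))}{\Delta(2b+\varphi(\mu))}=0.\]
Then $\lambda(s)=\lambda(s')$ or $\mu(s)=\mu(s')$.
\end{lemma}

\begin{proof}
Choose $\varphi$ uniformly at random. Since $K^4(3/4)^E<1$, we may assume that whenever $\lambda\ne\lambda'$ and $\mu\ne\mu'$, some coordinate is nonzero in both $\varphi(\lambda)-\varphi(\lambda')$ and $\varphi(\mu)-\varphi(\mu')$. Put $p=2a+\varphi(\lambda)$ and $q=2b+\varphi(\mu)$. Then $p+q$ is the sum of $2(a+b+\varphi(\lambda)\circ\varphi(\mu))$ and a vector in $\{0,1\}^E$. So in each coordinate, the integers $\Delta p$ and $\Delta q$ have sum in $\{-1,0,1\}$, and their product is at most zero. If both labels change, then in some coordinate both integers are odd, and $\ip{\Delta p}{\Delta q}<0$.
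\end{proof}

Finally, we need a well-spread family of rotations. Let
\[Y=B_r(r^{10}+2r^8),\qquad U=\{u\in\Z^r:r^{10}-r^9\le|u|\le r^{10}\},\qquad Z=[r^{2r-4}]\times B_r(r^8).\]
For $x\ge r^8$, the size of $B_r(x)$ is $1+o(1)$ times the volume of the ball of radius $x$. Therefore $|Y|=r^{O(r)}$, $|U|\ge|Y|/2$, and $|Z|=(1+o(1))|Y|/r^4$.

\begin{lemma}\label{lem:rot}
There are orthogonal $r\times r$ matrices $Q_\ell$, $\ell\in[r^{2r-4}]$, such that $\ip{u}{Q_\ell u}=|u|^2/r$ for all $u\in\R^r$, and for all $(u,y)\in U\times Y$, the set
\[\mathcal N(u,y)=\{\ell:|y-Q_\ell u|\le r^8+r^3\}\]
has at most $r^2$ elements.
\end{lemma}

\begin{proof}
Since $r$ is even, there is a skew-symmetric orthogonal matrix $J$. Let the matrices $J_\ell$ be conjugates of $J$ by independent uniformly random orthogonal matrices, and put $Q_\ell=r^{-1}I+\sqrt{1-r^{-2}}\,J_\ell$. These matrices are orthogonal and satisfy the first condition. For fixed $u\in U$, the point $Q_\ell u$ is uniform on an $(r-2)$-dimensional sphere of radius $\sqrt{1-r^{-2}}\,|u|$. Surface area is monotone under inclusion of convex bodies, so
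\[\mathbb P\bigl(\ell\in\mathcal N(u,y)\bigr)\le\left(\frac{r^8+r^3}{\sqrt{1-r^{-2}}\,(r^{10}-r^9)}\right)^{r-2}\le3r^{-(2r-4)}.\]
Thus $|\mathcal N(u,y)|\ge r^2$ with probability at most $3^{r^2}/(r^2)!$. A union bound over the $r^{O(r)}$ pairs $(u,y)$ completes the proof.
\end{proof}

\section{Upper bound}\label{sec:UB}

We fix the parameters
\[m=1000,\qquad w=r^{10},\qquad\Lambda=w^9,\qquad L=\Lambda^{m+1},\qquad\rho=Lw.\]
A \emph{$d$-frame} is a system with $T=V_1\times V_2\times B_d(\rho)$, where $v_1,v_2$ are the first two projections and $|V_1|=|V_2|=N$, which has the following additional structure. For $i=1,2$, each vertex of $V_i$ is a triple $(P_i,a_i,\gamma_i)$, consisting of a \emph{class} $P_i$, a \emph{position} $a_i\in B_d(\rho^3)$, and a \emph{label} $\gamma_i\in[K]$. The state $(v_1,v_2,e)$ has a third position
\[a_3=e-a_1-a_2\]
and a third label $\gamma_3\in[K]$, which depends only on $(v_1,v_2)$. The \emph{block} of the state is $(P_1,P_2)$. We require:
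\begin{enumerate}
\item[(F1)] Two states in the same block with the same $v_3$ have the same $a_3$ and the same $\gamma_3$.
\item[(F2)] Two states in the same block which agree in two of $\gamma_1,\gamma_2,\gamma_3$ agree in all three.
\item[(F3)] The four states of every balanced square lie in the same block.
\end{enumerate}
The \emph{cost} of the frame is $R|V_3|/N$. By (F1) and (F3), among the states of a balanced square, $a_i$ and $\gamma_i$ are determined by $v_i$ for every $i$. We will use this without comment when applying Lemma~\ref{lem:test}. The error vector $e$ allows later stages to perturb the equation $a_1+a_2+a_3=0$.

\begin{lemma}\label{lem:start}
There is an $r$-frame with $N,K\le r^{O(r)}$ and cost $r^{O(1)}$.
\end{lemma}

\begin{lemma}\label{lem:double}
Given a $d$-frame with $r\le d\le r^2/3$, there is a $d'$-frame with $2d\le d'\le3d$ in which $K$ is unchanged, $N$ is multiplied by at most $r^{O(d)}$, and the cost is multiplied by at most $r^{O(1)}$.
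\end{lemma}

\subsection{Proof of Lemma~\ref{lem:start}}

We add vectors modulo a large integer and use the rotations of Lemma~\ref{lem:rot} to keep track of the carries. Put $H=w\rho$ and $M=wH$. The vertices of $V_1$ and $V_2$ are all triples with
\[P_i\in\{0,\dots,w-1\}^r,\qquad a_i\in\{0,\dots,H-5\rho-1\}^r,\qquad\gamma_1\in Z\times U\times Y,\qquad\gamma_2\in U\times Z\times Y.\]
For each state, define
\[\kappa=\lfloor(P_1+P_2)/w\rfloor\in\{0,1\}^r,\qquad b_1=HP_1+a_1,\qquad b_2=HP_2+a_2,\qquad b_3=M\kappa+e-b_1-b_2.\]
Write $S_\ell=S_{Q_\ell}$. For $(\ell,c)\in Z$ and $u\in U$, consider the equation
\begin{equation}\label{eq:seed}
y=S_\ell(u)+c+\kappa.
\end{equation}
It implies that $y\in Y$ and $|y-Q_\ell u|\le r^8+2\sqrt r$, so $\ell\in\mathcal N(u,y)$. The product of the numbers $|\ell-\ell'|$ over $\ell'\in\mathcal N(u,y)\setminus\{\ell\}$ has at most $2r^3\log_2r$ prime factors. Let $p\le r^5$ be the least prime not dividing it, and call $(p,\ell\bmod p)$ the \emph{tag} of this solution.

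The label $\gamma_3$ has three components, and the $i$th components of $\gamma_1,\gamma_2,\gamma_3$ are related by rule $i$ below.

\emph{Rules 1 and 2.} The $i$th components of $\gamma_1$ and $\gamma_2$ supply $(\ell,c)\in Z$ and $u\in U$. The $i$th component of $\gamma_3$ consists of the vector $y$ given by~\eqref{eq:seed} and the tag.

\emph{Rule 3.} For fixed $\kappa$, the solutions of~\eqref{eq:seed} cover at least $|Z||U|/r^2\ge|Y|^2/(3r^6)$ pairs $(u,y)\in Y^2$. Choose independent random permutations $\alpha_\nu,\beta_\nu$ of $Y$ for $\nu\in[r^8]$. For fixed $\kappa$ and $y_1,y_2\in Y$, the probability that none of the pairs $(\alpha_\nu(y_1),\beta_\nu(y_2))$ is covered is at most $\exp(-r^2/3)$. We may therefore fix permutations for which this never happens. Given $\kappa$ and the third components $y_1,y_2$ of $\gamma_1,\gamma_2$, fix a triple $(\nu,\ell,c)$ such that $u=\alpha_\nu(y_1)\in U$ and $y=\beta_\nu(y_2)$ satisfy~\eqref{eq:seed}. This triple is the third component of $\gamma_3$.

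Let $v_3=(b_3,\gamma_3)$. The color of a state contains $\nu$ and the tags of all three rules. In addition, for each rule $i$, with $j<k$ the other two indices, we record
\[\ip uy\qquad\text{and}\qquad\ip{MS_\ell(u)+b_j}{My-b_k}.\]
This uses $r^{O(1)}$ colors. Each coordinate of $b_3$ lies in $[-M-H,\rho]$, so
\[N=(M-5w\rho)^r|Z||U||Y|\qquad\text{and}\qquad|V_3|\le(M+2H)^r\,r^{O(1)}|Z||Y|^2.\]
Since $(M+2H)/(M-5w\rho)=1+O(1/w)$, the cost is $r^{O(1)}$. Also, $N,K\le r^{O(r)}$.

Within a block, $\kappa$ is fixed and $b_3-a_3$ is constant, so (F1) holds. For (F2), note that given $(\ell,c)$, each of $u$ and $y$ determines the other. In rules 1 and 2, the pair $(u,y)$ and the tag determine $\ell$, and hence $c$. In rule 3, the triple $(\nu,\ell,c)$ was chosen as a function of $\kappa,y_1,y_2$. This proves (F2).

For (F3), take a balanced square of type $i$ and consider rule $i$. The states $s$ and $s'$ have the same $(\ell,c)$. If $i=3$, then they have the same $\nu$, and by balance so do all four states. Thus in all cases $u$ is determined by $v_j$ and $y$ by $v_k$. By~\eqref{eq:seed}, $|\Delta y-Q_\ell\Delta u|\le3\sqrt r$, so Lemma~\ref{lem:test} gives
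\[0=\ip{\Delta u}{\Delta y}\ge|\Delta u|^2/r-3\sqrt r\,|\Delta u|.\]
Hence $|\Delta u|,|\Delta y|\le r^2$, and it follows that $\ell(t)$ and $\ell(t')$ both belong to $\mathcal N(u(s),y(s))\cap\mathcal N(u(s'),y(s'))$. By balance, each of $t,t'$ has the same tag as one of $s,s'$. Therefore all four states have the same $\ell$.

We may now apply Lemma~\ref{lem:test} to $p=MS_\ell(u)+b_j$ and $q=My-b_k$. Since $q-p=Mc+b_i-e$, we obtain
\[|\Delta p|^2+|\Delta q|^2=|\Delta e|^2\le4\rho^2.\]
So every coordinate of $\Delta b_j$ and of $\Delta b_k$ is within $2\rho$ of a multiple of $M$. As $b_1+b_2+b_3\equiv e\pmod M$, every coordinate of $b_1,b_2,b_3$ in any of the four states is within $4\rho$, modulo $M$, of its value in $s$. Two vertices of $V_1$, or of $V_2$, with different classes are more than $5\rho$ apart modulo $M$ in some coordinate. Thus the four states lie in the same block. \qed

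\subsection{Proof of Lemma~\ref{lem:double}}

Let $D=m\lfloor d/(174m)\rfloor$, and let $G$ be the group of block-diagonal $D\times D$ matrices with $D/m$ diagonal blocks from $SO(m)$. Its dimension $d'=D(m-1)/2$ satisfies $2d\le d'\le3d$. We will attach an element $g_i\in G$ to each vertex so that $g_1g_2g_3$ is close to $I$ in every state. The old positions will force the four states of a balanced square to be close together in $G$, and local coordinates on $G$ will be the new positions.

\subsubsection*{Discretizing the group}

The \emph{entries} of $g\in G$ are the $mD\le2r^2$ entries of its diagonal blocks. Put
\[\eta_0=w^{-1},\qquad\eta_1=w^{-3},\qquad\eta_2=\rho^{-1}w^{-2},\qquad h=\eta_2^3,\qquad\sigma=w\eta_2^2.\]
Let $\omega\in[0,\eta_0)$ be a shift to be chosen. For $l=0,1,2$, the grid $\omega+\eta_l\Z$ cuts $\R$ into half-open intervals. Sorting elements by the intervals containing their entries partitions $G$ into \emph{$l$-cells} of diameter at most $r^2\eta_l$. These three partitions are nested, and we fix a representative of each cell. Call $g$ \emph{deep} if for each $l$, all its entries are at distance at least $\eta_l/w$ from $\omega+\eta_l\Z$. If $g$ is deep and $\|g-g'\|<\eta_l/w$, then $g$ and $g'$ lie in the same $l$-cell.

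\begin{lemma}\label{lem:net}
For a suitable $\omega$, there are nonempty finite sets $W_1,W_2,W_3$ with $|W_1|=|W_2|\le r^{O(d)}$ and $|W_3|\le8|W_1|$ which have the following properties.
\begin{enumerate}[(a)]
\item For $i=1,2$, each element of $W_i$ is a pair $(C_i,b_i)$, where $C_i$ is a $2$-cell and $b_i\in B_{d'}(\rho^3)$, and it is assigned a deep element $g_i\in C_i$.
\item We have $W_3\subset G$, and each choice of $(C_1,b_1)\in W_1$, $(C_2,b_2)\in W_2$, and $e'\in B_{d'}(\rho)$ is assigned an element $g_3\in W_3$ with $\|g_1g_2g_3-I\|\le\sigma$. For fixed $C_1,C_2$, this element determines $b_3=e'-b_1-b_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vol$ be the Riemannian volume on $G$, which is invariant under left and right translations, and identify the Lie algebra isometrically with $\R^{d'}$. We use the following standard facts. The map $\xi\mapsto\exp\xi$ is 1-Lipschitz, and each $g\in G$ equals $\exp\xi$ for some $\xi$ with $\|\xi\|\le2\|g-I\|$. On the ball $\|\xi\|\le r^{-2}$, this map is injective and has Jacobian in $[\frac12,1]$, because the singular values of its derivative have the form $|\sin\tau|/|\tau|$ with $|\tau|\le\|\xi\|$.

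Call $g$ \emph{very deep} if it is deep with $2\eta_l/w$ in place of $\eta_l/w$. For uniformly random $\omega$, a fixed $g$ fails to be very deep with probability at most $24r^2/w$. Fix $\omega$ so that the very deep elements have volume at least $\vol(G)/2$.

For a 2-cell $C$ with representative $c$, put $\Phi_1(\xi)=c\exp\xi$ and $\Phi_2(\xi)=(\exp\xi)c$. Let $W_i$ be the set of pairs $(C,b)$ with $b\in\Z^{d'}$ and $|hb|\le r^3\eta_2$ for which $g_i=\Phi_i(hb)$ is a deep element of $C$. Then $|b|\le\rho^3$ and $|W_i|\le r^{O(d)}$. Since $h\sqrt{d'}<\eta_2^2/4$, every very deep element lies in $\Phi_i(hb+[0,h)^{d'})$ for some $(C,b)\in W_i$. Thus $|W_i|\ge\vol(G)/(2h^{d'})$. Discard elements from the larger of $W_1,W_2$ to make their sizes equal.

Next, take a maximal $(\eta_2^2/2)$-separated subset of $G$. Its Voronoi regions have diameter at most $\eta_2^2$. Each contains a ball of radius $\eta_2^2/4$ in $G$, and so has volume at least $h^{d'}/2$. Subdividing these regions, we partition $G$ into at most $4\vol(G)/h^{d'}\le 8|W_1|$ pieces, each of volume at most $h^{d'}/2$. Let $W_3$ contain one point of each piece.

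Fix $C_1,C_2$ with representatives $c_1,c_2$, and put $\Phi_3(\xi)=c_2^{-1}(\exp\xi)c_1^{-1}$. The sets $\Phi_3(hb+[0,h)^{d'})$ with $|hb|\le3r^3\eta_2$ are disjoint and have volume at least $h^{d'}/2$. By Hall's theorem, we can assign distinct pieces to these sets so that each set meets its piece. This gives an injection from these vectors $b$ to $W_3$ which sends $b$ to a point within $2\eta_2^2$ of $\Phi_3(hb)$. Let $g_3$ be the image of $b_3$. Since $\Phi_1(hb_1)\Phi_2(hb_2)\Phi_3(hb_3)$ is conjugate in $G$ to $\exp(hb_1)\exp(hb_2)\exp(hb_3)$, we have
\[\|g_1g_2g_3-I\|\le2\eta_2^2+h\rho+(5r^3\eta_2)^2\le\sigma.\qedhere\]
\end{proof}

We also need approximations $\hat g_i$ of $g_i$ which depend only on $(C_1,C_2)$. Let $\hat g_1,\hat g_2$ be the representatives of $C_1,C_2$. Consider the $w$ grids $\rho^{-1}(\nu/w+\Z)$ with $\nu\in[w]$. A real number is at distance less than $1/(w\rho)$ from at most two of them. Hence we can fix $\nu=\nu(C_1,C_2)$ so that all entries of $(\hat g_1\hat g_2)^{-1}$ are at distance at least $1/(w\rho)$ from grid $\nu$. Since $\|g_3-(\hat g_1\hat g_2)^{-1}\|\le2r^2\eta_2+\sigma<1/(w\rho)$, these two elements lie in the same cell of the partition of $G$ defined by grid $\nu$. Let $\hat g_3$ be a fixed representative of that cell. Then $\hat g_3$ is also determined by $(g_3,\nu)$, and
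\begin{equation}\label{eq:hat}
\|\hat g_i-g_i\|\le r^2/\rho\qquad\text{for }i=1,2,3.
\end{equation}

\subsubsection*{Perturbing the old frame}

For $l\in[m]$, let $f_l\in\R^D$ have a 1 in the $l$th coordinate of each diagonal block and zeros elsewhere. The vectors $gf_1,\dots,gf_m$ have length $\sqrt D$ and together list all entries of $g\in G$. Let $q_l(g)\in\Z^D$ be obtained from $gf_l$ by replacing each coordinate $\tau$ by $\lfloor(\tau-\omega)/\eta_1\rfloor$, and put
\[\Theta(g)=\sum_{l=1}^m\Lambda^{m+1-l}q_l(g).\]
Then $|\Theta(g)|\le L$. Since $g^{-1}=g^T$, both $\Theta(g)$ and $\Theta(g^{-1})$ depend only on the 1-cell of $g$.

For each permutation $\pi=(i,j,k)$ of $(1,2,3)$, with sign $\eps$, define
\[x=g_j^{\eps},\qquad y=g_k^{-\eps},\qquad z=g_i^{\eps},\qquad\hat z=\hat g_i^{\eps}.\]
Lemma~\ref{lem:net}(b) gives
\begin{equation}\label{eq:law}
\|y-zx\|\le\sigma.
\end{equation}
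Let $\theta=\Theta(x)$ if $j\ne3$, and let $\theta=0$ otherwise. Similarly, let $\tilde\theta=\Theta(y)$ if $k\ne3$, and let $\tilde\theta=0$ otherwise. Writing $a\in\Z^D$ as $Lu+o$ with $u\in\Z^D$ and $o\in\{0,\dots,L-1\}^D$, define
\begin{equation}\label{eq:A}
A^\pi(a)=S_{\hat z^{-1}}\bigl(LS_{\hat z}(u)+o+\tilde\theta\bigr)+\theta.
\end{equation}
This map is a bijection of $\Z^D$ which depends only on $\pi$ and $(C_1,C_2)$. Up to rounding and translation, it rotates each of the cubes $Lu+\{0,\dots,L-1\}^D$ by $\hat z^{-1}$. Nevertheless it moves no point very far, since Lemma~\ref{lem:round} gives
\begin{equation}\label{eq:disp}
|A^\pi(a)-a|\le\sqrt D+L\sqrt D+2L\sqrt D+2L\le4L\sqrt D.
\end{equation}

A volume estimate gives $|B_D(9\sqrt D)|\le(9.5\sqrt{2\pi e})^D\le40^D$. By greedy coloring, there is a map $\lambda:\Z^D\to[40^D]$ which takes different values at any two distinct points at distance at most $9\sqrt D$. Let $\varphi:[40^D]\to\{0,1\}^{56D}$ be given by Lemma~\ref{lem:label}.

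Divide the $d\ge174D$ coordinates of the old frame into six groups of size $D$, indexed by the permutations $\pi$, three groups of size $56D$, indexed by $(1),(2),(3)$, and one remaining group, indexed by $0$. We use superscripts for restrictions to these groups. For $\pi=(i,j,k)$, put $\lambda^{\pi}=\lambda(\lfloor a_j^\pi/L\rfloor)$. Given $(C_1,C_2)$, we impose the following equations on $a_1,a_2,a_3\in\Z^d$:
\begin{align}
a_i^\pi+A^\pi(a_j^\pi)+a_k^\pi&=0&&\text{for each }\pi=(i,j,k),\label{eq:E1}\\
a_1^{(i)}+a_2^{(i)}+a_3^{(i)}+\varphi(\lambda^{(i,j,k)})\circ\varphi(\lambda^{(i,k,j)})&=0&&\text{for each }i,\label{eq:E2}\\
a_1^0+a_2^0+a_3^0&=0.\label{eq:E3}
\end{align}
Solving them in this order shows that any two of $a_1,a_2,a_3$ extend to a unique solution. By~\eqref{eq:disp}, every solution satisfies $|a_1+a_2+a_3|\le24L\sqrt D+\sqrt d\le\rho$.

\subsubsection*{The new frame}

For $i=1,2$, let $V_i'=V_i\times W_i$. The vertex $((P_i,a_i,\gamma_i),(C_i,b_i))$ has class $(P_i,a_i,C_i)$, position $b_i$, and label $\gamma_i$. Given a new state, define $a_3$ by \eqref{eq:E1}--\eqref{eq:E3}. The \emph{parent} of the new state is the old state $(v_1,v_2,a_1+a_2+a_3)$. It does not depend on the new error vector $e'$. The new state inherits $\gamma_3$ from its parent, and its third vertex is
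\[v_3'=(v_3,g_3,\nu)\in V_3\times W_3\times[w],\]
where $v_3$ is the third vertex of the parent. Properties (F1) and (F2) follow from those of the old frame and Lemma~\ref{lem:net}(b).

We need two more pieces of notation to define the colors. Let $\bar g_1,\bar g_2$ be the representatives of the 0-cells of $g_1,g_2$, let $\bar g_3=(\bar g_1\bar g_2)^{-1}$, and for $\pi=(i,j,k)$ put $\bar z=\bar g_i^{\eps}$. Also, let $a_j^*\in\Z^{6D}$ list the six vectors $a_j^\pi$, with $a_j^\pi$ replaced by $A^\pi(a_j^\pi)$ whenever $j$ is the middle entry of $\pi$, and let $a_j^{**}$ consist of the other $d-6D$ coordinates of $a_j$. Thus~\eqref{eq:E1} says that $a_1^*+a_2^*+a_3^*=0$.

A new state receives the color of its parent, and for every $\pi=(i,j,k)$ we record:
\begin{enumerate}
\item[(R1)] $\ip{a_j^\pi}{a_k^\pi}$;
\item[(R2)] $\ip{2a_j^{(i)}+\varphi(\lambda^{(i,j,k)})}{2a_k^{(i)}+\varphi(\lambda^{(i,k,j)})}$;
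\item[(R3)] $\ip{a_j^\pi}{yf_l}$ and $\ip{xf_l}{a_k^\pi}$ for each $l\in[m]$;
\item[(R4)] $\ip{\bar zx}{y}$, to precision $\sigma^2$;
\item[(R5)] $\ip{a_j^*}{a_k^*}$ and $\ip{a_j^{**}}{a_k^{**}}$.
\end{enumerate}
We have appended a bounded number of integers, each of absolute value at most $r^{O(1)}$. Together with Lemma~\ref{lem:net}, this gives the claimed bounds on $N$ and on the cost.

It remains to check (F3). Fix a balanced square of type $i$ in the new system. Its parents form a balanced square, so they lie in a single old block. In particular, $\Delta a_i=0$. Also, $g_i$ and $\hat g_i$ are determined by $v_i'$, so they are the same in $s$ and $s'$.

\emph{Step 1: finding a common cube.} Let $\pi=(i,j,k)$ be either of the two permutations starting with $i$. By~\eqref{eq:disp} and~\eqref{eq:E1}, $|\Delta a_j^\pi+\Delta a_k^\pi|\le8L\sqrt D$. The two summands are orthogonal by (R1). Hence $|\Delta a_j^\pi|\le8L\sqrt D$ and $|\Delta\lfloor a_j^\pi/L\rfloor|\le9\sqrt D$. By~\eqref{eq:E2}, (R2), and Lemma~\ref{lem:label}, at least one of the two permutations satisfies $\lambda^\pi(s)=\lambda^\pi(s')$. Fix this $\pi=(i,j,k)$ from now on. By the choice of $\lambda$, we have $\Delta\lfloor a_j^\pi/L\rfloor=0$.

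\emph{Step 2: comparing columns.} The states $s$ and $s'$ use the same $\hat z$ and the same $u$ in~\eqref{eq:A}. Therefore
\[-\Delta a_k^\pi=\hat z^{-1}(\Delta a_j^\pi+\Delta\tilde\theta)+\Delta\theta+\zeta\]
for some $\zeta$ with $|\zeta|\le2\sqrt D$. Taking the inner product with $(\Delta x)f_l$, a vector of length at most $2\sqrt D$, we find that
\[\bigl|\ip{\Delta a_k^\pi}{(\Delta x)f_l}+\ip{\Delta a_j^\pi+\Delta\tilde\theta}{\hat z(\Delta x)f_l}+\ip{\Delta\theta}{(\Delta x)f_l}\bigr|\le4D.\]
By~\eqref{eq:hat} and~\eqref{eq:law}, $|\hat z(\Delta x)f_l-(\Delta y)f_l|\le3r^3/\rho$. Since $|\Delta a_j^\pi+\Delta\tilde\theta|\le2Lr$, replacing $\hat z(\Delta x)f_l$ by $(\Delta y)f_l$ changes the left side by at most $6r^4/w\le1$. By (R3), both $\ip{\Delta a_k^\pi}{(\Delta x)f_l}$ and $\ip{\Delta a_j^\pi}{(\Delta y)f_l}$ have absolute value less than 2. Thus
\begin{equation}\label{eq:key}
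\bigl|\ip{\Delta\theta}{(\Delta x)f_l}+\ip{\Delta\tilde\theta}{(\Delta y)f_l}\bigr|\le4D+5\le w\qquad\text{for all }l\in[m].
\end{equation}

Call $x$ \emph{active} if $j\ne3$, and call $y$ \emph{active} if $k\neq3$. At least one of them is active, and an active matrix is deep in every state. We claim that $\Delta q_l(g)=0$ for every active $g\in\{x,y\}$ and every $l$. Otherwise, take the least $l$ for which this fails for some active $g$. Rounding is monotone, so each coordinate makes a nonnegative contribution to $\ip{\Delta q_l(g)}{(\Delta g)f_l}$. For active $g$, a coordinate in which $q_l(g)$ changes contributes at least $\eta_1/w=w^{-4}$, because $g$ is deep. For $l'>l$, we have $|\Delta q_{l'}(g)|\le3w^3\sqrt D$. Hence the sum in~\eqref{eq:key} is at least
\[\Lambda^{m+1-l}w^{-4}-24\Lambda^{m-l}w^3D\ge\Lambda^{m-l}(w^5-w^4)>w.\]
This contradiction proves the claim. So $\|\Delta x\|\le r^2\eta_1$ or $\|\Delta y\|\le r^2\eta_1$, and by~\eqref{eq:law},
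\[\delta:=\|\Delta x\|\le r^2\eta_1+2\sigma.\]

\emph{Step 3: improving the precision.} By~\eqref{eq:law} and the definition of a square, each of $g_1,g_2,g_3$ in any of the four states is within $\delta+4\sigma$ of its value in $s$. Since $\delta+4\sigma<\eta_0/w$ and $g_1,g_2$ are deep, the four states have the same $\bar g_1$ and $\bar g_2$, and hence the same $\bar z$. Moreover, $\|z-\bar z\|\le3r^2\eta_0\le\frac12$. Now (R4) and~\eqref{eq:law} give
\[2\sigma^2>\ip{\bar z\Delta x}{\Delta y}\ge\ip{\bar z\Delta x}{z\Delta x}-2\sigma\delta\ge\delta^2/2-2\sigma\delta.\]
Thus $\delta<5\sigma$. As $9\sigma<\eta_2/w$, the four states have the same $(C_1,C_2)$.

\emph{Step 4: recovering the old positions.} All six maps $A^{\pi'}$ are now common to the four states, so Lemma~\ref{lem:test} applies to (R5). The vectors $\Delta a_j^*$ and $\Delta a_k^*$ are orthogonal and have sum $-\Delta a_i^*=0$, so both vanish. Since the maps $A^{\pi'}$ are injective, $s$ and $s'$ agree in all the vectors $a_1^{\pi'},a_2^{\pi'},a_3^{\pi'}$, and hence in all the values $\lambda^{\pi'}$. Then~\eqref{eq:E2} and~\eqref{eq:E3} give $\Delta a_j^{**}+\Delta a_k^{**}=0$, and (R5) shows that these vectors vanish too. Consequently all four states have the same $a_j$ and $a_k$. By uniqueness in \eqref{eq:E1}--\eqref{eq:E3}, they also have the same $a_i$.

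The four states therefore agree in $(P_1,a_1,C_1)$ and in $(P_2,a_2,C_2)$, which is (F3). \qed

\subsection{Proof of Theorem~\ref{thm:table}}

Start with the frame of Lemma~\ref{lem:start}, and apply Lemma~\ref{lem:double} until the dimension $d$ first reaches $\max\{100\ln K,r\ln r\}$. Since $\ln K=O(r\ln r)$, this takes $O(\log\log r)$ steps, and the dimension remains $O(r\ln r)$. The resulting frame has cost $r^{O(\log\log r)}$. The dimensions grow geometrically, so $\ln N\le C_0r\ln^2r$ for an absolute constant $C_0\ge1$.

Given a large $n$, let $r$ be the largest even integer with $C_0r\ln^2r\le\ln n$. Then $r\le\ln n$ and $N\le n\le r^{2C_0d}$. Let $E=\lceil14\ln K\rceil$, and let $\varphi:[K]\to\{0,1\}^E$ be given by Lemma~\ref{lem:label}. Divide the coordinates into three groups $(1),(2),(3)$ of size $E$ and a group $0$ of size $d_0\ge d/2$. Write $a^*$ for the restriction of $a$ to the first three groups.

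We use group $0$ to adjust the number of vertices. Choose powers of two $M_1,\dots,M_{d_0}\le2r^{4C_0}$ whose product lies in $[n/N,2n/N)$. Let $M$ be the diagonal matrix with these entries, let $X=\prod_l\{0,\dots,M_l-1\}$, and let $V_i'=V_i\times X$ for $i=1,2,3$. Given $(v_1,b_1)\in V_1'$ and $(v_2,b_2)\in V_2'$, all three labels are determined. There are unique $a_3\in\Z^d$ and $b_3\in X$ such that
\[a_1^{(i)}+a_2^{(i)}+a_3^{(i)}+\varphi(\gamma_j)\circ\varphi(\gamma_k)=0\quad\text{whenever }\{i,j,k\}=\{1,2,3\},\qquad\sum_{i=1}^3(Ma_i^0+b_i)=0.\]
Each coordinate of $a_1+a_2+a_3$ lies in $\{0,-1,-2\}$, so $(v_1,v_2,a_1+a_2+a_3)$ is a state of the frame, which we again call the parent. We define a table on $V_1'\times V_2'$ by taking the third vertex to be $(v_3,b_3)$, where $v_3$ is the third vertex of the parent. Each state receives the color of its parent, and for every permutation $(i,j,k)$ we record
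\[\ip{2a_j^{(i)}+\varphi(\gamma_j)}{2a_k^{(i)}+\varphi(\gamma_k)},\qquad\ip{a_j^*}{a_k^*},\qquad\ip{Ma_j^0+b_j}{Ma_k^0+b_k}.\]

Consider a balanced square of type $i$. Its parents lie in one block by (F3), so $s$ and $s'$ have the same $a_i$, $b_i$, and $\gamma_i$. By the first inner product and Lemma~\ref{lem:label}, they also agree in $\gamma_j$ or in $\gamma_k$. By (F2), they agree in all three labels. It follows that
\[\Delta a_j^*+\Delta a_k^*=0\qquad\text{and}\qquad\Delta(Ma_j^0+b_j)+\Delta(Ma_k^0+b_k)=0.\]
In each equation the two summands are orthogonal by Lemma~\ref{lem:test}, so all four vanish. Since $Ma^0+b$ determines both $a^0$ and $b\in X$, we conclude that $s=s'$.

Finally, delete vertices from $V_1'$ and $V_2'$ until each has size $n$. The number of colors in the table, multiplied by $|V_3'|$, is at most
\[r^{O(1)}R\cdot|V_3|\cdot\frac{2n}{N}=n\,r^{O(\log\log r)}\le n(\log n)^{O(\log\log\log n)},\]
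as required. \qed

\end{document}
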